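\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\fx}{\mathsf{x}}
\newcommand{\fh}{\mathsf{h}}
\newcommand{\fv}{\mathsf{v}}
\newcommand{\fe}{\mathsf{e}}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}

\title[Tensor tomography for $C^{1,1}$ metrics]{Tensor tomography for $C^{1,1}$ metrics without a sign condition on the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the geodesic X-ray transform is solenoidally injective on symmetric tensor fields of every order for two classes of $C^{1,1}$ metrics. The first consists of all simple surfaces, with tensor fields in $H^1$. The second consists of all compact manifolds of dimension at least three that carry a strictly convex function, with tensor fields in $L^2$. Together they contain all simple $C^{1,1}$ manifolds of non-positive curvature. The potential has one more Sobolev derivative than the field.

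On surfaces we prove a Runge approximation theorem on the transport twistor space. In higher dimensions we prove unique continuation for the transport equation by a blow-up argument.
\end{abstract}

\maketitle

\section{Introduction}

How much of tensor tomography survives when the metric has only the derivatives needed for geodesics to be unique? For smooth metrics, solenoidal injectivity holds on simple manifolds of non-positive curvature~\cite{PS88} and on all simple surfaces~\cite{PSU13}. For tensors of low order it also holds in dimensions $n\ge3$ under a convex foliation condition~\cite{UV16,SUV18,dHUZ19}. Ilmavirta and Kykk\"anen~\cite{IK24} extended the first of these results to $C^{1,1}$ metrics. Their theorem applies to $C^{1,1}$ tensor fields and produces a Lipschitz potential. We extend the other two results to $C^{1,1}$ metrics, for tensors of all orders.

The smooth proofs of these two results invert a normal operator by pseudodifferential calculus. For a $C^{1,1}$ metric the kernel of that operator involves the Jacobian of the exponential map, which is merely bounded. We therefore work with the transport equation throughout, and we never differentiate the curvature.

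\subsection{Main results}

The manifold $M$ is compact, connected and smooth, with a smooth boundary and of dimension $n$. The metric $g$ is of class $C^{1,1}$. A smooth function is \emph{strictly convex} if its Hessian, which is a continuous tensor field, is positive definite. Simplicity is recalled in section~\ref{sec:defs}.

\begin{theorem}\label{thm:main}
Let $f$ be a symmetric $m$-tensor field on $M$, $m\ge0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $n=2$, $(M,g)$ is a simple $C^{1,1}$ manifold, and $f\in H^1(M)$.
\item[(b)] $n\ge3$, there is a strictly convex function on $M$, and $f\in L^2(M)$.
\end{enumerate}
Then $If=0$ if and only if $f=\sigma\nabla p$ for a symmetric $(m-1)$-tensor field $p\in H^1_0(M)$. (For $m=0$ this means $f=0$.) If also $f\in W^{k,q}(M)$ with $k\in\{0,1\}$ and $2\le q<\infty$, then $p\in W^{k+1,q}(M)$.
\end{theorem}

In case (b) conjugate points are allowed and the boundary need not be convex. The setting of~\cite[Theorem 1]{IK24} is a special case.

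\begin{corollary}\label{cor}
Let $(M,g)$ be a simple $C^{1,1}$ manifold whose sectional curvature is non-positive almost everywhere. The conclusions of theorem~\ref{thm:main} hold for $f\in L^2(M)$ if $n\ge3$, and for $f\in H^1(M)$ if $n=2$.
\end{corollary}

\subsection{Regularity discussion}

Geodesics of $C^{1,\alpha}$ metrics can branch when $\alpha<1$, so $C^{1,1}$ is the natural endpoint on the H\"older scale; see~\cite{IK24}. The two directions of the theorem in~\cite{IK24} involve different classes of potentials. In theorem~\ref{thm:main} they match, since $\sigma\nabla$ maps $W^{k+1,q}$ into $W^{k,q}$. A Lipschitz field in the kernel has a potential in $C^{1,\alpha}$ for all $\alpha<1$, and in $C^{1,1}$ if $m\le2$.

One would like to have solenoidal injectivity on $L^2$ for every simple $C^{1,1}$ manifold. We fall short of this in two ways. On surfaces we need $f\in H^1$. In dimensions $n\ge3$ we need a convex function, and simple manifolds need not have one~\cite{Ama26,Lam26}. To our knowledge, the general simple case with $n\ge3$ and $m\ge2$ is open even for smooth metrics.

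\subsection{Related results}

On simple $C^{1,1}$ manifolds, injectivity for Lipschitz functions and a corresponding result for one-forms were proved in~\cite{IK23}. Injectivity for functions in $L^2$ was obtained for simple $C^{n+8}$ metrics in~\cite{IKL23}. Kirkkopelto, Manu and Salo~\cite{KMS26} improved this to $L^p$, $1<p<\infty$, and $C^{5,\alpha}$ metrics. We know of no earlier result for $C^{1,1}$ metrics that allows positive curvature when $m\ge2$, or that allows $L^2$ fields without a symmetry assumption. For smooth metrics, the convex foliation method has been worked out for $m=0$ in~\cite{UV16}, for $m=1,2$ in~\cite{SUV18} and for $m=4$ in~\cite{dHUZ19}.

We borrow several ideas. The exponential weight and the parabolic scaling in section~\ref{sec:ucp} come from Uhlmann and Vasy~\cite{UV16,Vas20}. Lemma~\ref{lma:comm} is a variant of the commutator method of Jabin, Lin and Tadmor~\cite{JLT22} for averaging lemmas. Products of fiberwise holomorphic first integrals were used for tensor tomography on Anosov surfaces in~\cite{PSU14,Gui17}. The transport twistor space is that of Bohr and Paternain~\cite{BP23}. Appendix~\ref{app:runge} combines H\"ormander's $L^2$ method~\cite{Hor65} with Gromov's use of bounded primitives~\cite{Gro91}.

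\section{Proof of the main theorem}

\subsection{Basic definitions and notation}\label{sec:defs}

We extend $g$ as a $C^{1,1}$ metric to an open manifold containing $M$. In coordinates the geodesic vector field is
\begin{equation}\label{eq:X}
X=v\cdot\partial_x-\Gamma(x)(v,v)\cdot\partial_v,
\end{equation}
with $\Gamma$ Lipschitz. Its flow $\phi_t$ is locally bi-Lipschitz and preserves the measure $d\mathfrak m=\det g\,dx\,dv$. We identify a tensor field $f$ with the function $f_x(v,\dots,v)$. With $\tau$ the exit time from $M$, we set
\[
u^f(x,v)=\int_0^{\tau(x,v)}f(\phi_t(x,v))\,dt .
\]
The transform $If$ is the restriction of $u^f$ to the inward pointing unit vectors at $\partial M$. The symmetrized covariant derivative satisfies $\sigma\nabla p=Xp$.

In both cases of theorem~\ref{thm:main} the exit time is bounded on the unit sphere bundle $SM$. The orbits tangent to $\partial M$ fill a null set, as they form a Lipschitz image of a set of lower dimension. Hence Santal\'o's formula holds, and $I$ and $f\mapsto u^f$ are bounded on $L^2$. If $If=0$ and we extend $f$ and $u^f$ by zero, then $Xu^f=-f$ in the sense of distributions, also across $\partial M$.

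Following~\cite{IK23,IK24}, we call $(M,g)$ a \emph{simple $C^{1,1}$ manifold} if $M$ is the closed unit ball of $\R^n$ and the following hold.
\begin{enumerate}
\item[(A1)] There is $\eps_0>0$ with $\norm{XW}^2-(RW,W)\ge\eps_0\norm{W}^2$ in $L^2(SM)$ for all fields $W(x,v)\perp v$ that vanish at the boundary and have $W,XW\in L^2$. Here $RW=R(W,v)v$.
\item[(A2)] Any two points are joined by a unique geodesic through the interior, and its length is continuous in the endpoints.
\item[(A3)] The function $\tau^2$ is Lipschitz on $SM$.
\end{enumerate}
We will not need (A2).

Let $\PP_k$ be the space of polynomials in $v$ of degree at most $k$, with $\PP_{-1}=\{0\}$. A function $u(x,v)$ has \emph{degree at most $k$ over $U$} if $u(x,\cdot)\in\PP_k$ for almost every $x\in U$. On a surface we write $u=\sum_{k\in\mathbb Z}u_k$ for the Fourier series of a function on $SM$ in the fiber angle.

\subsection{Proof of the theorem}

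We first state the five lemmas that we need. Lemma~\ref{lma:ucp} is proved in sections~\ref{sec:avg} and~\ref{sec:ucp}, lemma~\ref{lma:surface} in sections~\ref{sec:energy} and~\ref{sec:twistor}, and the other three in section~\ref{sec:prelim}.

\begin{lemma}[Unique continuation]\label{lma:ucp}
Let $U\subset\R^n$, $n\ge3$, be an open set with a $C^{1,1}$ metric. Let $\psi$ be strictly convex, with $\psi(x_0)=0$ and $d\psi(x_0)\ne0$. Suppose that $u$ and $Xu$ are in $L^2_\loc(U\times(\R^n\setminus0))$ and that $Xu$ has degree at most $m$ over $U$. If $u$ has degree at most $m-1$ over $\{\psi>0\}$, then the same is true over a neighbourhood of $x_0$.
\end{lemma}

\begin{lemma}[Finite degree on surfaces]\label{lma:surface}
Let $(M,g)$ be a simple $C^{1,1}$ surface and let $u\in H^1_0(SM)$ be real. If $(Xu)_k=0$ for $\abs k>m$, then $u_k=0$ for $\abs k>\max(m-1,0)$.
\end{lemma}

\begin{lemma}\label{lma:uH1}
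On a simple $C^{1,1}$ manifold, $f\in H^1(M)$ and $If=0$ imply $u^f\in H^1_0(SM)$.
\end{lemma}

\begin{lemma}\label{lma:korn}
Let $p$ and $f$ be symmetric $L^2$ tensor fields supported in $M$, of orders $m-1$ and $m$, with $\sigma\nabla p=f$ across $\partial M$. Then $p\in H^1_0(M)$, and $p$ has the further regularity stated in theorem~\ref{thm:main}. If $m\le2$ and $f$ is Lipschitz on $M$, then $p\in C^{1,1}(M)$.
\end{lemma}

\begin{lemma}\label{lma:convexfn}
A simple $C^{1,1}$ manifold with almost everywhere non-positive sectional curvature carries a strictly convex function.
\end{lemma}

\begin{proof}[Proof of theorem~\ref{thm:main} and corollary~\ref{cor}]
The identity $I(\sigma\nabla p)=0$ holds for smooth $p$ supported in the interior, and hence for all $p\in H^1_0(M)$. Conversely, let $If=0$ and let $u=u^f$, extended by zero. Since $If=0$, we have $u(x,-v)=(-1)^{m-1}u(x,v)$. By lemma~\ref{lma:korn} it suffices to show that $-u$ is a symmetric $(m-1)$-tensor field.

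In case (a) this follows from lemmas~\ref{lma:uH1} and~\ref{lma:surface} and the parity of $u$.

In case (b) extend the convex function $\psi$ to a neighbourhood of $M$. We regard $u$ as a function of all $v\neq0$, homogeneous of degree $m-1$. Let $E\subset M$ be the smallest closed set outside of which $u$ has degree at most $m-1$. It has no isolated points. Suppose that $E\neq\emptyset$, and let $x_0$ maximize $\psi$ on $E$. If $d\psi(x_0)=0$, then $x_0$ is a strict local minimum of $\psi$, so it is isolated in $E$. If $d\psi(x_0)\ne0$, lemma~\ref{lma:ucp} gives $x_0\notin E$. Both are impossible, so $E=\emptyset$ and $u$ is a homogeneous polynomial in $v$.

The corollary follows from the theorem and lemma~\ref{lma:convexfn}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\begin{lemma}\label{lma:bdry}
On a simple $C^{1,1}$ manifold, the function $\psi_0=e^{\Lambda(\abs x^2-1)}-1$ is strictly convex near $\partial M$ when $\Lambda$ is large.
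\end{lemma}

\begin{proof}
Let $b=1-\abs x^2$ and let $(x,v)\in SM$ be tangent to $\partial M$. The exit time vanishes on outward vectors, so $\tau(x,v)=0$ by (A3). Again by (A3), the geodesic from $(1-s)x$ in the direction $v$ exits by the time $C\sqrt s$. Along it we have $b(0)\ge s$, $\dot b(0)=0$ and $\ddot b=X^2b(x,v)+o(1)$ as $s\to0$. Thus $X^2b(x,v)\le-2/C^2$. So the Hessian of $\abs x^2$ is positive on $T\partial M$, and composing with the exponential makes it positive definite.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lma:uH1}]
Let $\gamma$ be the maximal geodesic through a point of $SM$ and let $\ell$ be its length. By (A3), $\abs{d\tau}\le C/\tau$. Applying this at the midpoint of $\gamma$ and using $\tau\circ\phi_t=\tau-t$ gives $\abs{d\tau}\le C/\ell$. For $f\in C^1$, the value of $\abs f$ at the exit point of $\gamma$ is at most $\ell^{-1}\abs{If(\gamma)}+\int_\gamma\abs{df}$, where $df$ is the differential on $SM$. Differentiating the definition of $u^f$, we obtain
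\[
\abs{du^f}\le C\ell^{-1}\int_\gamma\abs{df}+C\ell^{-2}\abs{If(\gamma)} .
\]
By Santal\'o's formula, the first term has $L^2(SM)$ norm at most $C\norm f_{H^1}$. Now approximate the given field in $H^1$ by $C^1$ fields. The integral functions converge in $H^1$ on each set $\{\ell>\delta\}$. In the limit the second term vanishes, and so does the boundary trace. The remaining bound is independent of $\delta$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lma:korn}]
In coordinates, $\sigma\partial p-f$ is linear in $p$ with Lipschitz coefficients. Each derivative of $p$ of order $m$ is a constant linear combination of derivatives of $\sigma\partial p$ of order $m-1$~\cite[Section 2.2]{Sha94}. On a bounded Lipschitz domain, a distribution with gradient in $W^{l-1,q}$ belongs to $W^{l,q}$, for every $l\in\mathbb Z$ and $1<q<\infty$~\cite{AG94}. Therefore $\sigma\partial p\in W^{k,q}$ implies $p\in W^{k+1,q}$ on such domains.

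Applied across $\partial M$, this gives $p\in H^1$, and so $p\in H^1_0(M)$. Applied inside $M$ and iterated with the Sobolev embedding, it gives $p\in W^{k+1,q}(M)$. If $m\le2$, then $\partial^2p$ is a linear combination of first derivatives of $\sigma\partial p$, which proves the last claim.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lma:convexfn}]
Let $g_\eps(x)$ be the average of $g((1-\eps)x+\eps y)$ against a mollifier in $\abs y<1$. Then $g_\eps$ is smooth on $M$ and $g_\eps\to g$ in $C^1$. The tensor $R_{ijkl}$ is a constant linear combination of second derivatives of the metric, plus a continuous function of the metric and its first derivatives. Hence the sectional curvatures of $g_\eps$ are bounded above by $o(1)$.

For small $\eps$ the boundary is strictly convex for $g_\eps$, by lemma~\ref{lma:bdry}. The geodesics of $g_\eps$ have uniformly bounded length, because their limits are geodesics of $g$. So $g_\eps$ has no conjugate points, and it is simple in the classical sense~\cite[Theorem 3.8.2]{PSU23}. Fix an interior point $o$. The function $\psi=\frac12d_{g_\eps}(o,\cdot)^2$ is smooth, its gradient is bounded uniformly in $\eps$, and its $g_\eps$-Hessian is at least $\frac12g_\eps$ by Hessian comparison. Its $g$-Hessian differs from its $g_\eps$-Hessian by $o(1)$.
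\end{proof}

\section{Velocity averages}\label{sec:avg}

Let $(\xi,\eta)$ be dual to $(x,v)\in\R^n\times\R^n$, and let $\norm U_{s,t}=\norm{\jb\xi^s\jb\eta^t\hat U}$. Norms without subscripts are $L^2$ norms. For $R\ge1$ we put
\[
l=(R^2+\abs\eta^2)^{1/2},\qquad
[U]_R^2=\int R^2l^{-3}\jb\xi\abs{\hat U}^2\,d\xi\,d\eta .
\]

\begin{lemma}\label{lma:comm}
Let $X$ have the form~\eqref{eq:X} and let $\gamma=\norm\Gamma_{W^{1,\infty}}$. Let $U\in L^2$ have compact support in $\{\abs v\le\Lambda\}$, and suppose that $XU=F+G$. Then
\[
[U]_R^2\le\frac CR\big(\norm F_{-1/2,3/2}^2+\norm U^2\big)+C\norm G\norm U+C_{R,\Lambda}\gamma\norm U^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $U$ is smooth. Indeed, by Friedrichs' lemma the commutator of $X$ with a mollifier, applied to $U$, tends to zero in $L^2$, and it can be included in $G$.

Let $A$ be the Fourier multiplier with the symbol
\[
a=\frac{\xi\cdot\eta}{lD},\qquad D=(\abs\xi^2+l^2/R^2)^{1/2}.
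\]
Then $\abs a\le\abs\eta/l\le1$. Since $\abs\xi^2/D\ge\abs\xi-l/R$ and $D\ge l/R$, we have
\[
\xi\cdot\partial_\eta a
=\frac{\abs\xi^2}{lD}-\frac{(\xi\cdot\eta)^2}{l^3D}-\frac{(\xi\cdot\eta)^2}{R^2lD^3}
\ge\frac{R^2\abs\xi^2}{l^3D}-\frac1R
\ge\frac{R^2\jb\xi}{l^3}-\frac3R .
\]
Consequently
\[
2\operatorname{Re}(v\cdot\partial_xU,AU)=\int(\xi\cdot\partial_\eta a)\abs{\hat U}^2\ge[U]_R^2-\frac3R\norm U^2 .
\]
We also have $2\abs{(F,AU)}\le\frac12[U]_R^2+\frac2R\norm F_{-1/2,3/2}^2$, because $\abs\eta^2l/R^2\le\jb\eta^3/R$.

On the support of $U$, the rest of $X$ is a finite sum of terms $\Gamma_0(x)P(v)\partial_{v^i}$ with $\Gamma_0$ a component of $\Gamma$ and $P\in C_c^\infty$. It remains to bound the commutator of $A$ with such a term by $C_{R,\Lambda}\gamma$. This commutator equals $[A,\Gamma_0]P\partial_{v^i}+\Gamma_0[A,P\partial_{v^i}]$.

Write $a=l^{-1}\eta\cdot b(R\xi/l)$ with $b(\xi)=\xi/\jb\xi$. The kernel $\check b$ satisfies $\abs x\check b\in L^1$. So for fixed $\eta$ the operator $[A,\Gamma_0]$ has norm at most $C\gamma R/l$, which compensates for $\partial_{v^i}$. Moreover $\abs{\partial_\eta a}\le C/\jb\eta$ uniformly in $\xi$. So $[A,P\partial_{v^i}]$ is bounded, by Schur's test applied to its kernel in $\eta$.
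\end{proof}

Taking $R=1$ and $F=0$ gives the averaging estimate
\begin{equation}\label{eq:avg}
\Big\lVert\int U\varphi(v)\,dv\Big\rVert_{H^{1/2}}\le C\norm\varphi_{H^{3/2}}(\norm U+\norm{XU}).
\end{equation}
A dilation in $v$ shows that, for bounded $\gamma$, the constant grows at most polynomially in $\Lambda$.

In the next two lemmas $n\ge3$. We write $v=(\omega,\zeta)\in\R^{n-1}\times\R$ and $\OO=\{v:\omega\ne0\}$. A test function $\varphi$ \emph{annihilates} $\PP_k$ if $\int\varphi P\,dv=0$ for all $P\in\PP_k$.

\begin{lemma}\label{lma:split}
Let $\varphi\in C_c^\infty(\OO)$ annihilate $\PP_{m-1}$. For every unit vector $e$ and every $R\ge1$ we can write $\varphi=(e\cdot v)\varphi_1+\varphi_2$, where $\varphi_1$ annihilates $\PP_m$,
\[
\norm{\varphi_1}_{H^1}\le C_R
\qquad\text{and}\qquad
\int R^{-2}l^3\abs{\hat\varphi_2}^2\,d\eta\le C .
\]
Both functions are supported in a fixed compact subset of $\OO$. The constants are independent of $e$, and $C$ is independent of $R$.
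\end{lemma}

\begin{proof}
Since $n\ge3$, there is a unit vector $(\omega,0)$ orthogonal to $e$. Use orthonormal coordinates $(s,v')$ centred at this point, with $s=e\cdot v$. Let $\chi$ be an even cutoff equal to $1$ near $0$, and set $\varphi^0=(1-\chi(Rs))\varphi/s$. For $j+\abs\alpha\le m$ let $c_{j\alpha}=\int s^jv'^\alpha\varphi^0\,dv$.

The numbers $c_{0\alpha}$ are truncated principal value integrals, so they are bounded. For $j\ge1$ the assumption on $\varphi$ gives $c_{j\alpha}=-\int s^{j-1}v'^\alpha\chi(Rs)\varphi\,dv=O(R^{-j})$. Choose $\theta_{j\alpha}\in C_c^\infty(B(0,1/2))$ dual to the monomials $s^jv'^\alpha$, and set
\[
\varphi_1=\varphi^0-\sum c_{j\alpha}R^{j+1}\theta_{j\alpha}(Rs,v').
\]
This function annihilates $\PP_m$. The remainder $\varphi_2=\varphi-s\varphi_1$ is supported in $\abs s\le C/R$, and its derivatives of order $k$ are $O(R^k)$. The last estimate follows from $R^{-2}l^3\le R(1+\abs\eta^2/R^2)^2$.
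\end{proof}

\begin{lemma}\label{lma:liouville}
Let $u\in L^2_\loc(\R^n\times\OO)$, and let $f=v\cdot\partial_xu$ be a polynomial in $v$ of degree at most $m$ with distributional coefficients. Write $x=(y,z)$. Suppose that for some $c>0$ and every compact $\mathcal K\subset\OO$
\[
\norm u_{L^2(B(x,1)\times\mathcal K)}\le C_{\mathcal K}e^{-z-c\abs y^2}.
\]
Then $u$ has degree at most $m-1$.
\end{lemma}

\begin{proof}
After mollifying in $x$, we may assume that the coefficients of $f$ are smooth and that all their derivatives are $O(e^{-z-c\abs y^2/2})$. The decay of $u$ gives
\[
u(x,v)=-\int_0^\infty f(x+tv,v)\,dt=\int_{-\infty}^0f(x+tv,v)\,dt .
\]
So $u$ is smooth. Restrict $x$ to a hyperplane $z=z_0+a\cdot y$ and $v$ to the parallel hyperplane $\zeta=a\cdot\omega$. There the two formulas show that $u$ decays rapidly in $y$, and the Fourier transform in $y$ satisfies $i(\xi\cdot\omega)\hat u=\hat f$. For $\xi\ne0$ the polynomial $\hat f(\xi,\cdot)$ vanishes on $\xi^\perp\setminus0$, which is nonempty, and so it is divisible by $\xi\cdot\omega$. Thus $u(x,\cdot)$ is a polynomial of degree at most $m-1$ on each hyperplane $\zeta=a\cdot\omega$.

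A generic pair of vectors $v_0,v_1$ lies in such a hyperplane, and then $(v_1\cdot\partial_v)^mu(x,v_0)=0$. Hence all $v$-derivatives of order $m$ vanish on the connected set $\OO$.
\end{proof}

\section{Unique continuation}\label{sec:ucp}

\begin{proof}[Proof of lemma~\ref{lma:ucp}]
Choose coordinates $x=(y,z)$ centred at $x_0$ with $z=\psi-\delta\abs y^2$. For small $\delta>0$ the function $z$ is strictly convex near $x_0$, and $u$ has degree at most $m-1$ outside $E=\{z\le-\delta\abs y^2\}$. Fix a small $c>0$. All geodesic segments used below start within distance $O(\sqrt c)$ of $x_0$ and have length $O(\sqrt c)$, so they stay in the chart.

\emph{Step 1: Rescaling.}
For $\eps>0$ use the variables
\[
(Y,Z,\omega,\zeta)=(y/\eps,\ z/\eps^2,\ (v^1,\dots,v^{n-1}),\ v^n/\eps).
\]
In them $X_\eps=\eps X$ again has the form~\eqref{eq:X}. More precisely,
\[
X_\eps=\omega\cdot\partial_Y+\zeta\partial_Z+\Pi_x(\omega,\omega)\partial_\zeta+\dots,
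\]
where $\Pi_x$ is the restriction of $-\Gamma^n(x)$ to $\R^{n-1}$ and is positive definite. The omitted Christoffel symbols are $O(\eps)$, and all Christoffel symbols have Lipschitz constant $O(\eps)$ in $(Y,Z)$. From now on $v=(\omega,\zeta)$, and all norms refer to the rescaled variables.

Fix $\varphi_\alpha\in C_c^\infty(\OO)$, $\abs\alpha\le m$, dual to the monomials $v^\alpha$. Set
\[
u_\eps=u-\sum_{\abs\alpha<m}v^\alpha\int u\varphi_\alpha\,dv,
\qquad f_\eps=X_\eps u_\eps .
\]
Both vanish outside $E$, and
\begin{equation}\label{eq:gauge}
\int u_\eps\varphi_\alpha\,dv=0\quad\text{for }\abs\alpha<m .
\end{equation}
The function $f_\eps$ is a polynomial of degree at most $m$ in $v$. By~\eqref{eq:avg} its coefficients are in $H^{-1/2}_\loc$. Let $N_\eps(x)$ be the $H^{-1/2}$ norm of these coefficients after multiplication by the translate to $x$ of a fixed cutoff, which equals $1$ on the unit ball. Then $N_\eps\le C\eps^{-C}$ by~\eqref{eq:avg}. Put
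\[
S_\eps=\sup_{z\ge-c}e^{Z}N_\eps .
\]

We will use the following duality. Let $\varphi$ be a test function, and suppose that the orbits from its support lie over $\{z>0\}$ at all times in $[t_0,t_0+1]$. Let $\vartheta$ be a cutoff with $\vartheta=1$ on $[0,t_0]$ and $\vartheta=0$ after $t_0+1$. Then $w=\int_0^\infty\vartheta(t)\varphi\circ\phi_{-t}\,dt$ is Lipschitz and $X_\eps w=\varphi$ over $E$, where $\phi_t$ is the flow of $X_\eps$. Hence
\begin{equation}\label{eq:dual}
\int u_\eps\varphi\,d\mathfrak m=-\int f_\eps w\,d\mathfrak m .
\end{equation}
There is an analogous formula with time reversed.

\emph{Step 2: The case of small $S_\eps$.}
Suppose that $S_\eps\le e^{-c/(2\eps^2)}$ along a sequence $\eps\to0$. Undoing the scaling costs only powers of $\eps$. So, in the original variables, the coefficients of $Xu_\eps$ tend to zero in $H^{-1}_\loc$ on $\{z>-c/4\}$. The function $z$ increases along orbits that start with $v^n>0$. Formula~\eqref{eq:dual}, written in the original variables, shows that $u_\eps\to0$ in the sense of distributions on $\{z>-c/4,\ v^n>0\}$. Reversing time gives the same for $v^n<0$. Since $u-u_\eps$ has degree at most $m-1$, so does $u$ over $\{z>-c/4\}$, and we are done.

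We may therefore assume that $S_\eps>e^{-c/(2\eps^2)}$ for all small $\eps$. We will derive a contradiction.

\emph{Step 3: Blow-up.}
Choose $\eps_j\to0$ and points $x_j$ at which $e^ZN_{\eps_j}\ge S_{\eps_j}/2$. Since $N_\eps\le C\eps^{-C}$, we have $z(x_j)\ge-2c/3$ for large $j$. We may assume that $\Pi_{x_j}\to\Pi$. Translate $x_j$ to the origin of the rescaled variables and divide by $N_{\eps_j}(x_j)$. The resulting functions satisfy $X_ju_j=f_j$ and
\begin{equation}\label{eq:N}
N_j(0)=1,\qquad N_j\le2e^{-Z}\quad\text{for }Z\ge-c/(3\eps_j^2).
\end{equation}
Let $(Y,Z,\omega,\zeta)$ be a point with $\Lambda^{-1}\le\abs\omega\le\Lambda$, and let $B$ be the ball of radius $1/(2\Lambda)$ around it. We claim that
\begin{equation}\label{eq:growth}
\limsup_j\norm{u_j}_{L^2(B)}\le C_\Lambda\jb\zeta^Ce^{-Z}.
\end{equation}
Suppose that $\zeta\ge0$; otherwise reverse time. By strict convexity and conservation of speed, for large $j$ the orbits from $B$ satisfy
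\[
Z(t)\ge Z-C_\Lambda+c_\Lambda t^2,\qquad\abs{v(t)}\le C_\Lambda(\jb\zeta+t).
\]
Apply~\eqref{eq:dual} with $\varphi\in C_c^\infty(B)$. A partition of unity in $t$ splits $w$ into pieces $w_k$ coming from the times $\abs{t-k}\le1$, and $\norm{w_k}+\norm{X_jw_k}\le C\norm\varphi$. The support of $w_k$ lies over at most $C_\Lambda(\jb\zeta+k)^C$ unit balls. On each of them we pair the coefficients of $f_j$, bounded by~\eqref{eq:N}, with the velocity moments of $w_k$, bounded by~\eqref{eq:avg}. The density of $\mathfrak m$ is uniformly Lipschitz, so it is a bounded multiplier on $H^{1/2}$. The result is
\[
\Big\lvert\int u_j\varphi\,d\mathfrak m\Big\rvert\le C_\Lambda\sum_{k\ge0}(\jb\zeta+k)^Ce^{-Z-c_\Lambda k^2}\norm\varphi,
\]
which proves~\eqref{eq:growth}.

\emph{Step 4: The weak limit.}
In this step and the next we use the \emph{straight variables}
\[
x=(Y,\,Z-\tfrac12\Pi(Y,Y)),\qquad v=(\omega,\,\zeta-\Pi(Y,\omega)).
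\]
This change is linear in the velocity. In the straight variables $X_j$ has the form~\eqref{eq:X} with $\Gamma_j\to0$ in $W^{1,\infty}_\loc$. By~\eqref{eq:growth} a subsequence of $u_j$ converges weakly in $L^2_\loc(\R^n\times\OO)$, and the limit satisfies the assumptions of lemma~\ref{lma:liouville}. So the limit has degree at most $m-1$, and it vanishes by~\eqref{eq:gauge}. Thus $u_j\rightharpoonup0$.

\emph{Step 5: Strong convergence of averages.}
We show that for $\chi_1\in C_c^\infty(\R^n)$ and any $\varphi\in C_c^\infty(\OO)$ that annihilates $\PP_{m-1}$,
\begin{equation}\label{eq:strong}
\Big\lVert\chi_1\int u_j\varphi\,dv\Big\rVert_{H^{1/2}}\to0 .
\end{equation}
Let $\mathcal K$ be the compact set from lemma~\ref{lma:split}. The function $t=Y\cdot\omega/\abs\omega^2$ satisfies $v\cdot\partial_xt=1$. Put
\[
\chi_T=\chi_0(x-tv,v)\,\vartheta(t/T),\qquad U_j=\chi_Tu_j .
\]
Here $\vartheta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$, and $\chi_0\in C_c^\infty(\R^n\times\OO)$ is chosen so that $\chi_T=1$ near $\operatorname{supp}\chi_1\times\mathcal K$ for all large $T$. We have $X_jU_j=\chi_Tf_j+G_j$ with $G_j=(X_j\chi_T)u_j$.

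On the support of $\chi_T$ the old variables satisfy $Z\ge c't^2-C$ and $\abs\zeta\le C\jb t$. The function $v\cdot\partial_x\chi_T$ vanishes for $\abs t<T$, and $\Gamma_j\to0$. Therefore~\eqref{eq:growth} gives
\[
\limsup_j\norm{U_j}\le C,\qquad\limsup_j\norm{G_j}\le Ce^{-T},
\]
with $C$ independent of $T$. By~\eqref{eq:N}, $\norm{\chi_Tf_j}_{-1/2,3/2}\le C_T$. Lemma~\ref{lma:comm} now yields
\begin{equation}\label{eq:small}
\limsup_j\,[U_j]_R^2\le C_T/R+Ce^{-T}.
\end{equation}

Let $V_j(\xi,v)$ be the Fourier transform of $\chi_1U_j$ in $x$. For each $\xi\ne0$ split $\varphi$ by lemma~\ref{lma:split} with $e=\xi/\abs\xi$. By the Cauchy--Schwarz inequality in $\eta$,
\[
\int\jb\xi\Big\lvert\int V_j\varphi_2\,dv\Big\rvert^2d\xi\le C[\chi_1U_j]_R^2\le C[U_j]_R^2 .
\]
For $v$ near $\mathcal K$ we have $v\cdot\partial_x(\chi_1U_j)=\chi_1f_j+h_j$, with $h_j$ bounded in $L^2_xH^{-1}_v$. Since $\varphi_1$ annihilates $\PP_m$,
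\[
\Big\lvert\int V_j\,(e\cdot v)\varphi_1\,dv\Big\rvert\le C_R\abs\xi^{-1}\norm{\hat h_j(\xi,\cdot)}_{H^{-1}} .
\]
So the frequencies $\abs\xi>\Xi\ge1$ contribute at most $C[U_j]_R^2+C_R/\Xi$ to the square of the norm in~\eqref{eq:strong}. The contribution of $\abs\xi\le\Xi$ tends to zero by step 4 and dominated convergence. Let $j$, $\Xi$, $R$ and $T$ tend to infinity in this order. Then~\eqref{eq:small} gives~\eqref{eq:strong}.

By~\eqref{eq:small} with $R=1$, the norm in~\eqref{eq:strong} is also at most $C\norm\varphi_{H^{3/2}}$, uniformly in $j$, for $\varphi$ supported in a fixed compact set. Expanding in a Fourier series in $x$, we see that~\eqref{eq:strong} remains true when $\varphi$ depends smoothly on $x$ and annihilates $\PP_{m-1}$ for every $x$. In particular,~\eqref{eq:strong} holds in the variables of step 3.

\emph{Step 6: Contradiction.}
Return to the variables of step 3. The coefficient of $v^\alpha$ in $f_j$ is
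\[
\int(X_ju_j)\varphi_\alpha\,dv=\sum_i\partial_i\int u_jv^i\varphi_\alpha\,dv+\int u_j\operatorname{div}_v\big(\Gamma_j(v,v)\varphi_\alpha\big)\,dv .
\]
The last term tends to zero weakly in $L^2_\loc$, and so strongly in $H^{-1/2}_\loc$. By~\eqref{eq:gauge} we may subtract a combination of the $\varphi_\beta$, $\abs\beta<m$, from $v^i\varphi_\alpha$ so that it annihilates $\PP_{m-1}$. Then~\eqref{eq:strong} shows that the first term also tends to zero in $H^{-1/2}_\loc$. This contradicts $N_j(0)=1$.
\end{proof}

\section{Energy estimates on surfaces}\label{sec:energy}

From now on $(M,g)$ is a simple $C^{1,1}$ surface, extended to a neighbourhood of the disc. With $\psi_0$ from lemma~\ref{lma:bdry} and a small $s>0$, let $M_i=\{\psi_0\le is\}$ for $i=1,2$. By convexity, a geodesic of $M_2$ that leaves a set $\{\psi_0\le s'\}$, $s'\ge0$, does not return to it. Geodesic segments in $M_2\setminus M$ have length $O(\sqrt s)$.

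Choose a $C^{1,1}$ orthonormal coframe $e^1,e^2$ and put $\fe=e^1+ie^2$. Its connection form $\omega_{12}$ is Lipschitz, and the Gaussian curvature $K$ is bounded. Let $\theta$ be the fiber angle, so that $\fe(v)=e^{i\theta}$. The forms defined by $\fx+i\fh=e^{-i\theta}\fe$ and $\fv=d\theta+\omega_{12}$ satisfy
\begin{equation}\label{eq:structure}
d\fx=\fv\wedge\fh,\qquad d\fh=-\fv\wedge\fx,\qquad d\fv=-K\,\fx\wedge\fh .
\end{equation}
Let $X,H,V$ be the dual frame. The operators $X_\pm=\frac12(X\mp iH)$ change the Fourier mode by $\pm1$, and $X_+^*=-X_-$.

\begin{lemma}\label{lma:riccati}
If $s$ is small, there are $\kappa>0$ and $r\in L^\infty(SM_2)$ with $Xr+r^2+K=-\kappa$.
\end{lemma}

\begin{proof}
Fix bounds $K_0$ for $\abs K$ and $\ell_0$ for the lengths of geodesics. Call a function $k$ on $[0,\ell]$, with $\abs k\le K_0$ and $\ell\le\ell_0$, \emph{$\eps$-admissible} if
\[
\int_0^\ell(\dot w^2-kw^2)\,dt\ge\eps\int_0^\ell w^2\,dt\quad\text{for all }w\in H^1_0(0,\ell).
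\]
Extend $k$ by zero and use the weak-$*$ topology. Then the $\eps$-admissible pairs $(k,\ell)$ form a compact set.

Test (A1) with the functions $\chi(\gamma)w(t/\ell(\gamma))$, where $\chi$ is any Lipschitz cutoff on the transversal geodesics and $w$ runs through a countable dense subset of $C_c^\infty(0,1)$. By Santal\'o's formula, the curvature along almost every maximal geodesic of $M$ is $\eps_0$-admissible. A maximal geodesic of $M_2$ either has length $O(\sqrt s)$, or it prolongs one of $M$ by two pieces of that length. For small $s$ the curvature along almost every one of them is therefore $\eps_0/2$-admissible. Otherwise, as $s\to0$, normalized test functions would converge to one that violates the $\eps_0$-admissibility of a limit pair.

Let $\kappa=\eps_0/4$ and let $k$ be $\eps_0/2$-admissible. The solution of $\ddot j+(k+\kappa)j=0$ with $j(0)=0$ and $\dot j(0)=1$ is positive on $(0,\ell]$. So the solution with $j(0)=1$ and $\dot j(0)=r_0$ is positive on $[0,\ell]$ for all large $r_0$. Solutions depend continuously on $k$ in the $C^1$ norm. By compactness one $r_0$ works for all pairs, with a uniform positive lower bound for $j$. Put $r=\dot j/j$ along each geodesic.
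\end{proof}

For $w$ vanishing at the boundary of $SM_2$, lemma~\ref{lma:riccati} gives
\begin{equation}\label{eq:Q}
Q(w)\coloneqq\norm{Xw}^2-(Kw,w)=\norm{Xw-rw}^2+\kappa\norm w^2\ge c(\norm{Xw}^2+\norm w^2).
\end{equation}
We also have the Pestov identity
\begin{equation}\label{eq:pestov}
\norm{VXu}^2=Q(Vu)+\norm{Xu}^2
\qquad\text{for }u\in H^1_0(SM_2)\text{ with }VXu\in L^2;
\end{equation}
compare~\cite[Lemma 9]{IK23}. For smooth compactly supported functions of $(x,\theta)$ it follows from~\eqref{eq:structure} by the usual integration by parts, because the frame is Lipschitz. By density it holds for finite Fourier sums in $H^1_0$. In general we apply it to the Fej\'er means $S_Nu$. The $k$th mode of $V[X,S_N]u$ vanishes for $\abs k>N+1$, and otherwise its norm is at most $\frac{\abs k}N(\norm{X_+u_{k-1}}+\norm{X_-u_{k+1}})$. So $V[X,S_N]u\to0$ in $L^2$.

A \emph{first integral} over $M_i$ is a sequence of modes $(w_k)_{k\ge0}$ such that
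\begin{equation}\label{eq:rec}
X_+w_{k-1}+X_-w_{k+1}=0\quad\text{for all }k\in\mathbb Z
\end{equation}
over the interior of $M_i$, where $w_k=0$ for $k<0$. We call it \emph{tame} if $w_0=0$ and $\sum k^{-2}\norm{w_k}^2<\infty$.

\begin{lemma}\label{lma:tame}
\begin{enumerate}
\item Every $q\in L^2(SM_2)$ of mode $1$ with $X_-q=0$ is the term $w_1$ of a tame first integral over $M_2$.
\item Let $u\in H^1$ be supported in $SM$, and let $(Xu)_k=0$ for $\abs k>m$. Then $\sum_{k\le m}((Xu)_k,w_k)=0$ for every tame first integral over $M_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi$ be a finite sum of smooth compactly supported modes of even orders $k\ge2$, and put $F=X\varphi$. Note that $(XV\varphi)_1=2iF_1$. By~\eqref{eq:pestov} and~\eqref{eq:Q},
\[
\sum_{k\ge3}(k^2-1)\norm{F_k}^2=Q(V\varphi)\ge4c\norm{F_1}^2 .
\]
The Riesz theorem gives odd modes $w_3,w_5,\dots$ with $\sum k^{-2}\norm{w_k}^2<\infty$ and $(F_1,q)+\sum_{k\ge3}(F_k,w_k)=0$ for all such $\varphi$. Together with $w_1=q$ and vanishing even modes, they satisfy~\eqref{eq:rec}.

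(2) Integrate by parts against $\sum_{k\le N}w_k$ with $N\ge m$. By~\eqref{eq:rec}, the sum in question equals $(X_-u_N,w_{N-1})+(X_-u_{N+1},w_N)$. These numbers divided by $N$ are absolutely summable, by the Cauchy--Schwarz inequality. As they do not depend on $N$, they vanish.
\end{proof}

A product of tame first integrals need not be tame. The next section shows that it can be approximated by tame ones.

\section{The twistor space}\label{sec:twistor}

Let $\ZZ_i$ be the product of the interior of $M_i$ and the open unit disc, with the disc coordinate $\mu=e^{-\rho+i\theta}$. Define an almost complex structure $J$ by declaring $\fe-\mu^2\bar\fe$ and $d\mu+i\mu\omega_{12}$ to be of type $(1,0)$. These forms are Lipschitz. For $\mu\ne0$ they are multiples of
\[
\vartheta_1=\sinh\rho\,\fx+i\cosh\rho\,\fh,\qquad\vartheta_2=\fv+i\,d\rho .
\]
By~\eqref{eq:structure}, $d\vartheta_1=\vartheta_2\wedge(\sinh\rho\,\fh-i\cosh\rho\,\fx)$, and $d\vartheta_2=-K\fx\wedge\fh$ is of type $(1,1)$. So $J$ is formally integrable, and $\Omega=\vartheta_1\wedge\vartheta_2$ is closed.

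A formally integrable Lipschitz almost complex structure has local holomorphic coordinates of class $C^1$~\cite{HT03}. Thus $\ZZ_i$ is a complex surface, and the word ``smooth'' will refer to this structure. The set $\{\mu=0\}$ is a complex curve. The form $\Omega$ is holomorphic off this curve and has size $\abs\mu^{-2}$ near it.

For a real tangent vector $\xi$, the $(0,1)$-vector $T=\xi+iJ\xi$ has the form
\begin{equation}\label{eq:T}
T=a(\cosh\rho\,X+i\sinh\rho\,H)+b(V+i\partial_\rho),\qquad a,b\in\mathbb C .
\end{equation}
We use the Hermitian metric
\[
\abs\xi_0^2=\cosh^2\!\rho\,\abs a^2+\frac{\abs b^2}{\sinh^2\rho},
\quad\text{that is,}\quad
g_0=\fx^2+\coth^2\!\rho\,\fh^2+\frac{\fv^2+d\rho^2}{\sinh^2\rho}.
\]
It extends to a continuous metric across $\mu=0$.

Since $\cosh\rho\,X+i\sinh\rho\,H=e^{-\rho}X_++e^\rho X_-$, a series $W=\sum_{k\ge0}e^{-k\rho}w_k$ that converges in $L^2_\loc$ is holomorphic exactly when~\eqref{eq:rec} holds. Here weak solutions are in $H^1_\loc$ by ellipticity, so the change to holomorphic coordinates is allowed. The holomorphic $2$-forms on $\ZZ_i$ are the forms $W\Omega$ with $W$ holomorphic and $w_0=w_1=0$. The form $\Omega\wedge\bar\Omega$ is a constant times $\sinh2\rho\,d\rho$ times the Liouville measure. Therefore
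\begin{equation}\label{eq:L2}
\int_{\ZZ_i}W\Omega\wedge\overline{W\Omega}=c\sum_{k\ge2}\frac{\norm{w_k}^2}{k^2-1}.
\end{equation}
So square integrable holomorphic $2$-forms give tame first integrals.

The next two lemmas are proved in appendices~\ref{app:form} and~\ref{app:runge}.

\begin{lemma}\label{lma:form}
\begin{enumerate}
\item There is a closed $2$-form $\beta_0$ on $\ZZ_2$ with measurable coefficients such that $\abs{\beta_0}_0\le C$ and $\beta_0(\xi,J\xi)\ge c\abs\xi_0^2$.
\item There is a smooth real $1$-form $\lambda$ on $\ZZ_1$ such that $(d\lambda)^{1,1}$ is a complete Hermitian metric. This metric is bounded below by $cg_0$, and both $\lambda$ and $d\lambda$ are bounded in it.
\end{enumerate}
\end{lemma}

\begin{lemma}[Runge approximation]\label{lma:runge}
Let $\ZZ$ be a connected complex surface. Let $\lambda$ be a smooth real $1$-form such that $(d\lambda)^{1,1}$ is a complete Hermitian metric in which $\lambda$ and $d\lambda$ are bounded. Let $\varrho$ be the distance from a fixed point, and let $\Phi$ be a smooth plurisubharmonic function with $0\le\Phi\le C(1+\varrho)$. Then every holomorphic $2$-form $F$ with $\int F\wedge\bar F\,e^{-\Phi}<\infty$ is a locally uniform limit of square integrable holomorphic $2$-forms.
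\end{lemma}

\begin{proof}[Proof of lemma~\ref{lma:surface}]
Extend $u$ by zero and put $f=Xu$. If $m\le1$, then $\norm{Vf}\le\norm f$. So $Q(Vu)\le0$ by~\eqref{eq:pestov}, and $Vu=0$ by~\eqref{eq:Q}. Let $m\ge2$, and assume that the lemma holds for $m-1$.

Let $z$ be a $C^1$ isothermal coordinate on a neighbourhood of $M_2$. Then $q_1=dz(v)$ has mode $1$, is bounded away from zero and infinity, and satisfies $X_-q_1=0$. Take any $q\in L^2(SM_2)$ of mode $m$ with $X_-q=0$, and write $q=q_1^{m-1}q_2$. Then $X_-q_2=0$. By lemma~\ref{lma:tame} there are holomorphic functions $W_1,W_2$ on $\ZZ_2$ that come from tame first integrals with first terms $q_1,q_2$.

We claim that $\abs{W_i}\le C(1+\rho^{-C})$ on $\ZZ_1$. Tameness gives $\norm{W_i(\cdot,\rho)}_{L^2(SM_2)}\le C/\rho$ for $\rho\le2$. Put $d^cw=-dw\circ J$. The real and imaginary parts of $W_i$ solve $d(d^cw\wedge\beta_0)=0$. By lemma~\ref{lma:form} this is a divergence form equation that is uniformly elliptic with respect to $g_0$. On a ball of radius $c\rho$ in the coordinates $(x,\theta,\rho)$, with $\rho\le1$, the metric $g_0$ is uniformly comparable to a constant metric with eigenvalues between $1$ and $\rho^{-2}$. After a linear change of variables, the local boundedness estimate~\cite[Theorem 8.17]{GT01} proves the claim for $\rho\le1$. The region $\rho\ge1$ over $M_1$ is compact in $\ZZ_2$.

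Since the metric of lemma~\ref{lma:form}(2) dominates $cg_0$, we have $\log(1/\rho)\le C(1+\varrho)$. So
\[
\Phi=m\log(1+\abs{W_1}^2+\abs{W_2}^2)
\]
satisfies the assumptions of lemma~\ref{lma:runge} on $\ZZ_1$. The form $F=W_1^{m-1}W_2\,\Omega$ is holomorphic because $m\ge2$. The integral $\int F\wedge\bar Fe^{-\Phi}$ is finite, since $\abs{W_1^{m-1}W_2}^2\le e^\Phi$ and $\Omega\wedge\bar\Omega$ is integrable over $\rho\le1$.

Consider the functional $L(W\Omega)=\sum_{k\le m}(f_k,w_k)$ on holomorphic $2$-forms on $\ZZ_1$. It is continuous for locally uniform convergence, because $f$ is supported over $M$. It vanishes on square integrable forms by~\eqref{eq:L2} and lemma~\ref{lma:tame}. Lemma~\ref{lma:runge} gives $L(F)=0$, that is, $(f_m,q)=0$.

The elliptic operator $X_+$, acting on functions of mode $m-1$ in $H^1_0(SM_2)$, has closed range in $L^2$. The orthogonal complement of the range consists of the functions $q$ above. So $f_m=X_+p$ with $p\in H^1_0(SM_2)$ of mode $m-1$. Extended by zero, $p\bar q_1^{\,m-1}$ is an antiholomorphic function of $z$ outside $M$, and it vanishes outside $M_2$. Hence $p$ is supported in $SM$. The function $u-p-\bar p$ now satisfies the assumptions of the lemma with $m-1$ in place of $m$, and the induction is complete.
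\end{proof}

\appendix

\section{Construction of the one-form}\label{app:form}

\begin{proof}[Proof of lemma~\ref{lma:form}]
For real $1$-forms we have $(\nu_1\wedge\nu_2)(\xi,J\xi)=\operatorname{Im}(\overline{\nu_1(T)}\nu_2(T))$. In the notation~\eqref{eq:T}, the forms $\fx\wedge\fh$ and $\fv\wedge d\rho$ therefore take the values $\cosh\rho\sinh\rho\,\abs a^2$ and $\abs b^2$ on $(\xi,J\xi)$.

\emph{Step 1: Positivity near $\rho=0$.}
Let $k(\rho,t)=(2\pi(\cosh\rho-\cos t))^{-1}$. Then $k\sinh\rho$ is the Poisson kernel, and we write $P[\cdot]$ for the Poisson integral in the fiber. A prime denotes evaluation at the angle $\theta+t$, so that $\fh'=\cos t\,\fh-\sin t\,\fx$. With $r$ from lemma~\ref{lma:riccati}, define
\[
\lambda_r=\int_{-\pi}^\pi k\,r'\fh'\,dt .
\]
At a fixed angle, the exterior derivative of $r\fh$ in $x$ is $Xr\,\fx\wedge\fh+\omega_{12}\wedge\partial_\theta(r\fh)$. Integrating by parts in the angle gives
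\begin{equation}\label{eq:dlr}
d\lambda_r=\frac{P[Xr]}{\sinh\rho}\,\fx\wedge\fh+\int_{-\pi}^\pi r'\,\nu\wedge\fh'\,dt,
\qquad\nu=\partial_\rho k\,d\rho-\partial_tk\,\fv .
\end{equation}
This computation is for smooth $r$. By Friedrichs' lemma,~\eqref{eq:dlr} holds in the sense of distributions whenever $r$ and $Xr$ are bounded. With $\Delta=\cosh^2\rho-\cos^2t$ we have
\[
\abs{\nu(T)}=\frac{\abs b\,\Delta^{1/2}}{2\pi(\cosh\rho-\cos t)^2},
\qquad\abs{\fh'(T)}=\abs a\,\Delta^{1/2}.
\]
The product of these is $\abs a\abs b\,k(\cosh\rho+\cos t)\le2\abs a\abs b\,k\cosh\rho$. In particular $\abs{d\lambda_r}_0\le C$. Now use $-K-Xr=r^2+\kappa$ and $P[r^2]\ge P[\abs r]^2$:
\begin{align*}
d\Big(\frac\fv{\sinh\rho}-\lambda_r\Big)(\xi,J\xi)
&\ge\cosh\rho\,\Big(\frac{\abs b^2}{\sinh^2\rho}+(P[r^2]+\kappa)\abs a^2-\frac{2\abs a\abs bP[\abs r]}{\sinh\rho}\Big)\\
&\ge\Big(\frac{\abs b}{\sinh\rho}-\abs aP[\abs r]\Big)^2+\kappa\abs a^2 .
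\end{align*}
For $\rho\le1$ this is at least $c\abs\xi_0^2$.

\emph{Step 2: Global positivity.}
Choose a smooth $c_1(\rho)$ with $c_1'<0$ that equals $1/\sinh\rho$ for $\rho\le1$ and is a multiple of $e^{-2\rho}$ for large $\rho$. Let $\chi(\rho)$ equal $1$ for $\rho\le1$ and $0$ for $\rho\ge2$. Let $\varpi$ be a bounded primitive of the area form $\fx\wedge\fh$ on $M_2$. Put
\[
\beta_0=d(c_1\fv-\chi\lambda_r+C_1\varpi).
\]
The form $c_1\fv$ is Lipschitz across $\mu=0$. For $\rho\ge1$, the term $-c_1'\abs b^2$ is at least $c\abs b^2/\sinh^2\rho$. The last summand contributes $C_1\cosh\rho\sinh\rho\abs a^2\ge0$ for all $\rho$. For $\rho\ge1$ the other terms are $O(\abs a^2)$, apart from terms $O(\abs a\abs b)$ supported in $1\le\rho\le2$. Taking $C_1$ large proves (1).

\emph{Step 3: A bounded primitive.}
The forms $c_1\fv$ and $\varpi$ are bounded in $g_0$, but $\lambda_r$ need not be. Let $\tilde r$ be $r$ multiplied by a cutoff in $x$ that equals $1$ on $M_1$ and is supported in $\{\psi_0<4s/3\}$. By step 1, the closed form $\beta_1=d(\chi\lambda_{\tilde r})$ is bounded in $g_0$. Let $\tilde X$ be $X$ multiplied by a non-negative cutoff that equals $1$ on $\{\psi_0\le5s/3\}$ and has compact support in the interior of $M_2$. Its flow $\tilde\phi_t$ acts on $(x,\theta)$ and leaves $\rho$ fixed.

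For large $t_1$, the image of $SM_1$ under $\tilde\phi_{-t_1}$ misses the support of $\beta_1$. So the homotopy formula, which extends to Lipschitz flows and closed locally bounded forms by mollification, gives
\[
\beta_1=d\int_{-t_1}^0\tilde\phi_t^*(i_{\tilde X}\beta_1)\,dt\quad\text{on }\ZZ_1 .
\]
On $SM_1$ the differential of $\tilde\phi_t$ is bounded and maps $X$ to a bounded multiple of $X$. Hence it is bounded in $g_0$ for $\rho\le2$. Also $\abs{\tilde X}_0\le C$. We conclude that $\beta_0=d\lambda_0$ on $\ZZ_1$, with $\abs{\lambda_0}_0\le C$.

\emph{Step 4: Completeness.}
Let $h=-\log(s-\psi_0)$, so that $dd^ch=e^h\,dd^c\psi_0+dh\wedge d^ch$. We have $d^c\psi_0=\coth\rho\,X\psi_0\,\fh-\tanh\rho\,H\psi_0\,\fx$, and therefore
\begin{align*}
dd^c\psi_0&=(\coth\rho\,X^2\psi_0+\tanh\rho\,H^2\psi_0)\,\fx\wedge\fh
+\frac{\fv\wedge(H\psi_0\,\fh-X\psi_0\,\fx)}{\sinh\rho\cosh\rho}\\
&\quad-d\rho\wedge\Big(\frac{X\psi_0}{\sinh^2\rho}\,\fh+\frac{H\psi_0}{\cosh^2\rho}\,\fx\Big).
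\end{align*}
On $(\xi,J\xi)$ the first term is non-negative near $\partial M_1$ by convexity, and it is $O(\abs\xi_0^2)$ everywhere. Each of the other two terms is at most $\abs b\abs{d\psi_0(T)}/(\sinh\rho\cosh\rho)$ in absolute value. Thus
\[
dd^ch(\xi,J\xi)\ge\tfrac12\abs{dh(T)}^2-C\abs\xi_0^2 .
\]
For small $\delta>0$, the formula $\abs\xi_1^2=\abs\xi_0^2+\delta\,dd^ch(\xi,J\xi)$ therefore defines a Hermitian metric that dominates a multiple of $\abs\xi_0^2+\abs{dh(T)}^2$. It is continuous, since $d^ch$ is determined by $\fe-\mu^2\bar\fe$ and so is $C^1$ in $(x,\mu)$. It is complete, because $h-\log(1-\abs\mu^2)$ is an exhaustion function with bounded gradient. After decreasing $\delta$, the form $\lambda=\lambda_0+\delta\,d^ch$ satisfies
\[
\abs\lambda_1+\abs{d\lambda}_1\le C,\qquad d\lambda(\xi,J\xi)\ge c\abs\xi_1^2 .
\]

Finally we smooth $\lambda$ by de Rham's regularization~\cite[\S15]{dR84}. This operation commutes with $d$. It averages pullbacks under diffeomorphisms that can be taken arbitrarily close to the identity in the strong $C^1$ topology. Since $J$ and $\abs{\,\cdot\,}_1$ are continuous, the two displayed inequalities survive with slightly worse constants. This proves (2).
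\end{proof}

\section{Proof of the approximation lemma}\label{app:runge}

\begin{proof}[Proof of lemma~\ref{lma:runge}]
Write $\beta=d\lambda$ and $\beta'=\beta^{1,1}$, and let $\norm\cdot_\Psi$ be the $L^2$ norm with weight $e^{-\Psi}$. In steps 1--3, $\Psi$ is any smooth plurisubharmonic function, and no constant depends on it. Let $D=d-\partial\Psi\wedge{}=D'+\db$ be the Chern connection of the weight. Then $D^2=-i\Theta$ with $\Theta=i\partial\db\Psi\ge0$.

\emph{Step 1: An a priori estimate.}
Let $\alpha$ be a compactly supported $(1,0)$-form. Denote the self-dual and anti-self-dual parts of $2$-forms by superscripts $\pm$. The form $(D\alpha)^+$ is the sum of $D'\alpha$ and a multiple of $\beta'$. By Stokes' theorem,
\[
\norm{(D\alpha)^+}_\Psi^2-\norm{(D\alpha)^-}_\Psi^2
=\int D\alpha\wedge\overline{D\alpha}\,e^{-\Psi}
=\int i\alpha\wedge\bar\alpha\wedge\Theta\,e^{-\Psi}\ge0 .
\]
Stokes' theorem and the boundedness of $\lambda$ also give
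\[
\norm\alpha_\Psi^2=C\int i\alpha\wedge\bar\alpha\wedge d\lambda\,e^{-\Psi}\le C\norm\alpha_\Psi\norm{D\alpha}_\Psi .
\]
So $\norm\alpha_\Psi\le C\norm{(D\alpha)^+}_\Psi$. Apply this to $e^{\chi/2}\alpha$. We find $\delta>0$ such that
\begin{equation}\label{eq:apriori}
\norm\alpha_{\Psi-\chi}\le C\norm{(D\alpha)^+}_{\Psi-\chi}
\end{equation}
for every Lipschitz function $\chi$ with $\abs{d\chi}\le\delta$.

\emph{Step 2: A uniqueness statement.}
For functions $\varphi$ and $y$ put
\[
B(\varphi,y)=\int iD'\varphi\wedge\overline{Dy}\wedge\beta\,e^{-\Psi}.
\]
We claim that if $y$ is smooth, $\norm y_\Psi<\infty$ and $B(\varphi,y)=0$ for all $\varphi\in C_c^\infty$, then $y=0$. For $\varphi\in C_c^\infty$, expanding $D\varphi=D'\varphi+\db\varphi$ shows that
\[
2\operatorname{Re}B(\varphi,\varphi)
=\int iD\varphi\wedge\overline{D\varphi}\wedge\beta\,e^{-\Psi}
+\int\big(iD'\varphi\wedge\overline{D'\varphi}-i\db\varphi\wedge\overline{\db\varphi}\big)\wedge\beta'e^{-\Psi}.
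\]
Since $\beta$ is closed, the first integral equals $\int\abs\varphi^2\Theta\wedge\beta'e^{-\Psi}\ge0$. The second is a positive constant times $\norm{D\varphi}_\Psi^2$. Moreover $\beta\wedge\beta\ge\beta'\wedge\beta'$, so
\[
\norm\varphi_\Psi^2\le C\int\abs\varphi^2\beta\wedge d\lambda\,e^{-\Psi}\le C\norm\varphi_\Psi\norm{D\varphi}_\Psi .
\]
For a real cutoff $\zeta$, compare $B(\zeta y,\zeta y)$ with $B(\zeta^2y,y)=0$. This gives
\[
\norm{\zeta y}_\Psi\le C\norm{D(\zeta y)}_\Psi\le C\norm{y\,d\zeta}_\Psi .
\]
By completeness there are cutoffs $\zeta_j\to1$ with $\sup\abs{d\zeta_j}\to0$. The claim follows.

\emph{Step 3: Solving the $\db$-equation.}
Let $\chi$ be bounded with $\abs{d\chi}\le\delta$, and let $f$ be a smooth compactly supported $(2,1)$-form with $\db f=0$. By~\eqref{eq:apriori} and the Riesz theorem, there are a $(2,0)$-form $G$ and a function $y$ such that $\norm G_{\Psi+\chi}+\norm y_{\Psi+\chi}\le C\norm f_{\Psi+\chi}$ and
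\[
\int f\wedge\bar\alpha\,e^{-\Psi}=-\int(G+y\beta')\wedge\overline{D\alpha}\,e^{-\Psi}
\]
for all test forms $\alpha$ of type $(1,0)$.

Take $\alpha=D'\varphi$. The left side vanishes because $\db f=0$, and $D\alpha$ is of type $(1,1)$. So $\int\bar y\,DD'\varphi\wedge\beta'e^{-\Psi}=0$ for all $\varphi\in C_c^\infty$. This is an elliptic equation with smooth coefficients, so $y$ is smooth. We may replace $\beta'$ by $\beta$ in it, and integration by parts then gives $B(\varphi,y)=0$. Since $\chi$ is bounded, step 2 shows that $y=0$. Therefore $\db G=f$.

\emph{Step 4: Approximation.}
Let $\mathcal A(\Psi)$ be the space of holomorphic $2$-forms with finite norm $\norm\cdot_\Psi$. We show that $\mathcal A(\Psi)$ is dense in $\mathcal A(\Psi+\delta\varrho)$. Given $F$ in the latter space, put $f_j=\db\zeta_j\wedge F$. Let $\chi_j=\delta\min(\varrho,R_j)$, where $R_j$ is so large that $\chi_j=\delta\varrho$ on the support of $\zeta_j$. Step 3 gives $G_j$ with $\db G_j=f_j$ and
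\[
\norm{G_j}_{\Psi+\delta\varrho}\le\norm{G_j}_{\Psi+\chi_j}\le C\norm{f_j}_{\Psi+\delta\varrho}\to0 .
\]
Since $\chi_j$ is bounded, $\zeta_jF-G_j\in\mathcal A(\Psi)$. These forms converge to $F$ in norm, and hence locally uniformly.

Now take $\Psi=t\Phi$ with $t\ge0$. The growth assumption gives $\mathcal A((t+\delta/C)\Phi)\subset\mathcal A(t\Phi+\delta\varrho)$, and $\delta$ does not depend on $t$. After finitely many steps we find that $\mathcal A(\Phi)$ lies in the locally uniform closure of $\mathcal A(0)$.
\end{proof}

\begin{thebibliography}{dHUZ19}

\bibitem[AG94]{AG94}
C.~Amrouche and V.~Girault.
Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension.
{\em Czechoslovak Math. J.}, 44, 1994.

\bibitem[Ama26]{Ama26}
S.~Amar.
A simple manifold with no convex foliation in three dimensions and above.
arXiv:2611.39351.

\bibitem[BP23]{BP23}
J.~Bohr and G.~P. Paternain.
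The transport Oka--Grauert principle for simple surfaces.
{\em J. \'Ec. polytech. Math.}, 10, 2023.

\bibitem[dHUZ19]{dHUZ19}
M.~V. de~Hoop, G.~Uhlmann, and J.~Zhai.
Inverting the local geodesic ray transform of higher rank tensors.
{\em Inverse Problems}, 35, 2019.

\bibitem[dR84]{dR84}
G.~de~Rham.
{\em Differentiable manifolds}.
Springer, 1984.

\bibitem[Gro91]{Gro91}
M.~Gromov.
K\"ahler hyperbolicity and $L_2$-Hodge theory.
{\em J. Differential Geom.}, 33, 1991.

\bibitem[GT01]{GT01}
D.~Gilbarg and N.~S. Trudinger.
{\em Elliptic partial differential equations of second order}.
Springer, 2001.

\bibitem[Gui17]{Gui17}
C.~Guillarmou.
Invariant distributions and X-ray transform for Anosov flows.
{\em J. Differential Geom.}, 105, 2017.

\bibitem[H\"or65]{Hor65}
L.~H\"ormander.
$L^2$ estimates and existence theorems for the $\bar\partial$ operator.
{\em Acta Math.}, 113, 1965.

\bibitem[HT03]{HT03}
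C.~D. Hill and M.~Taylor.
Integrability of rough almost complex structures.
{\em J. Geom. Anal.}, 13, 2003. arXiv:0710.2310.

\bibitem[IK23]{IK23}
J.~Ilmavirta and A.~Kykk\"anen.
Pestov identities and X-ray tomography on manifolds of low regularity.
{\em Inverse Probl. Imaging}, 17, 2023.

\bibitem[IK24]{IK24}
J.~Ilmavirta and A.~Kykk\"anen.
Tensor tomography on negatively curved manifolds of low regularity.
{\em J. Geom. Anal.}, 34, 2024. arXiv:2303.08208.

\bibitem[IKL23]{IKL23}
J.~Ilmavirta, A.~Kykk\"anen, and K.~Lam.
Microlocal analysis of the X-ray transform in non-smooth geometry.
arXiv:2309.12702.

\bibitem[JLT22]{JLT22}
P.-E. Jabin, H.-Y. Lin, and E.~Tadmor.
Commutator method for averaging lemmas.
{\em Anal. PDE}, 15, 2022.

\bibitem[KMS26]{KMS26}
P.~Kirkkopelto, M.~Manu, and M.~Salo.
Regularity for the geodesic X-ray transform in nonsmooth geometry.
arXiv:2606.14221.

\bibitem[Lam26]{Lam26}
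K.~Lam.
Simple manifolds need not admit strictly convex foliations.
arXiv:2611.39358.

\bibitem[PS88]{PS88}
L.~N. Pestov and V.~A. Sharafutdinov.
Integral geometry of tensor fields on a manifold of negative curvature.
{\em Sibirsk. Mat. Zh.}, 29, 1988.

\bibitem[PSU13]{PSU13}
G.~P. Paternain, M.~Salo, and G.~Uhlmann.
Tensor tomography on surfaces.
{\em Invent. Math.}, 193, 2013.

\bibitem[PSU14]{PSU14}
G.~P. Paternain, M.~Salo, and G.~Uhlmann.
Spectral rigidity and invariant distributions on Anosov surfaces.
{\em J. Differential Geom.}, 98, 2014.

\bibitem[PSU23]{PSU23}
G.~P. Paternain, M.~Salo, and G.~Uhlmann.
{\em Geometric inverse problems, with emphasis on two dimensions}.
Cambridge University Press, 2023.

\bibitem[Sha94]{Sha94}
V.~A. Sharafutdinov.
{\em Integral geometry of tensor fields}.
VSP, 1994.

\bibitem[SUV18]{SUV18}
P.~Stefanov, G.~Uhlmann, and A.~Vasy.
Inverting the local geodesic X-ray transform on tensors.
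{\em J. Anal. Math.}, 136, 2018.

\bibitem[UV16]{UV16}
G.~Uhlmann and A.~Vasy.
The inverse problem for the local geodesic ray transform.
{\em Invent. Math.}, 205, 2016.

\bibitem[Vas20]{Vas20}
A.~Vasy.
A semiclassical approach to geometric X-ray transforms in the presence of convexity.
Preprint, 2020.

\end{thebibliography}

\end{document}
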